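# Uniqueness of the equilibrium state of Coulomb and Riesz gases at high temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The microscopic equilibrium states of a Coulomb or Riesz gas are the minimizers of the Leblé–Serfaty free energy. We prove that at high temperature there is exactly one minimizer, for every dimension $d\ge2$ and every interaction $|x|^{-s}$ with $s>0$ and $d-2\le s<d$. This includes three-dimensional jellium. The minimizer is isotropic and mixing, and it is the limit of the averaged local statistics for every admissible confining potential. For the planar logarithmic gas the same conclusions hold for all $0<\beta\le2$. The main tool is a Poincaré inequality for spatial birth–death dynamics that needs neither an integrable interaction nor a volume-independent bound on the birth rate.

## 1. Introduction

### 1.1 The problem

Let $d\ge2$. We consider two cases:

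* the *Riesz case*: $g(x)=|x|^{-s}$ with $s>0$ and $d-2\le s<d$, which is the Coulomb gas when $s=d-2$;
* the *planar logarithmic case*: $d=2$ and $g(x)=-\log|x|$, with the convention $s=0$.

The gas of $N$ particles in a confining potential $V$ has law
$$\mathbb P_{N,\beta}\propto\exp\Big(-\frac\beta2N^{-s/d}\Big[\sum_{i\ne j}g(x_i-x_j)+N\sum_iV(x_i)\Big]\Big)\,dx_1\cdots dx_N .$$
Its macroscopic density is the equilibrium measure $\mu_V$, with support $\Sigma$. The microscopic configuration seen from $x$ and the tagged empirical field are
$$\mathcal C_x=\sum_i\delta_{N^{1/d}(x_i-x)},\qquad \mathrm{Emp}_N=\frac1{|\Sigma|}\int_\Sigma\delta_{(x,\mathcal C_x)}\,dx .$$

Leblé and Serfaty [LS] proved that $\mathrm{Emp}_N$ is governed by the free energy
$$\mathcal F^m_\beta(P)=\frac\beta2\,\mathbb W(P,m)+\mathrm{ent}(P),$$
defined on stationary point processes $P$. Here $\mathbb W(P,m)$ is the renormalized energy per unit volume in a neutralizing background of density $m$, and $\mathrm{ent}$ is the specific relative entropy with respect to the unit Poisson process. Write $\mathcal F_\beta=\mathcal F_\beta^1$.

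Is the minimizer unique? The question is raised among the open questions of [LS], and again by Armstrong and Serfaty after Theorem 3 of [AS]. Without uniqueness, the large deviation principle gives neither convergence of $\mathrm{Emp}_N$ nor universality of its limit.

### 1.2 Best previous results

* **Dimension one.** Uniqueness holds at every temperature, by Erbar–Huesmann–Leblé [EHL] for the logarithm and Huesmann–Müller [HM] for $0<s<1$. Both use displacement convexity, which relies on the ordering of the line.
* **Dimension $d\ge2$.** Leblé [Le] proved that minimizers tend to the Poisson process as $\beta\to0$. Subsequential local limits of Coulomb gases exist by [AS].
* **Debye screening.** Imbrie [Im], building on Brydges–Federbush [BF], constructed a state of weakly coupled three-dimensional jellium with exponentially decaying correlations. His cluster expansion treats one grand-canonical limit with special boundary conditions. It does not exclude other equilibrium states.
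* **The planar logarithmic gas.** A recent preprint of Boursier and Leblé [BL] concerns the existence of a fluid phase for this model. I have not had access to its text, and I claim no priority in the planar logarithmic case.
* **Short-range gases.** Baguley, Göbel and Pappik [BGP] derive uniqueness from fast relaxation of spatial birth–death dynamics. Göbel et al. [G+] reach the spectral threshold of Kondratiev–Kuna–Ohlerich [KKO] for exponentially decaying repulsive potentials; see also [KVZ]. These results need a pair potential with $\int|1-e^{-\phi}|<\infty$ and a bounded activity. Both conditions fail here.

To my knowledge, in the Riesz case with $d\ge2$, uniqueness was not known for any $\beta>0$.

### 1.3 Results

For continuous, compactly supported $\psi\ge0$, let $\mathcal L_P(\psi)=\int e^{-\mathcal C(\psi)}\,dP(\mathcal C)$ be the Laplace functional of $P$.

**Theorem 1.** *There is $\beta_0=\beta_0(d,s)>0$, with $\beta_0=2$ in the planar logarithmic case, such that the following hold for $0<\beta\le\beta_0$.*

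1. *$\mathcal F_\beta$ has a unique minimizer $P_\beta$. Moreover, for each $\psi$ there is $c>0$ such that every stationary $P$ satisfies*
$$\mathcal F_\beta(P)-\mathcal F_\beta(P_\beta)\ge c\,|\mathcal L_P(\psi)-\mathcal L_{P_\beta}(\psi)|^2 .$$
2. *The map $\beta\mapsto P_\beta$ is weakly continuous, and $\beta\mapsto\min\mathcal F_\beta$ is $C^1$ on $(0,\beta_0)$.*
3. *$P_\beta$ is invariant under all isometries and is mixing under translations.*

Thus at high temperature there is no first-order transition and no translational or orientational order.

When $\beta m^{s/d}\le\beta_0$, let $P_{\beta,m}$ be the dilation of $P_{\beta m^{s/d}}$ that has intensity $m$. Call $V$ *admissible* if it satisfies hypotheses (H1)–(H6) of [LS].

**Theorem 2.** *Let $V$ be admissible and let $\beta\,(\sup\mu_V)^{s/d}\le\beta_0$.*

1. *$\mathrm{Emp}_N$ converges in probability to $|\Sigma|^{-1}\int_\Sigma\delta_x\otimes P_{\beta,\mu_V(x)}\,dx$.*
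2. *For $s=d-2$, under the hypotheses of [AS, Theorem 3], the empirical field averaged over a cube of side $RN^{-1/d}$ around a bulk point $x_0$ converges in probability to $P_{\beta,\mu_V(x_0)}$ whenever $1\ll R\ll N^{1/d}$.*
3. *If $V$ is radial, then no spatial averaging is needed at most centres: for every $\psi$,*
$$\int_\Sigma\big|\mathbb E_{N,\beta}\,e^{-\mathcal C_x(\psi)}-\mathcal L_{P_{\beta,\mu_V(x)}}(\psi)\big|\,dx\to0 .$$

I do not prove a rate of decay of correlations, or convergence of the law of $\mathcal C_x$ at every prescribed centre.

### 1.4 Method and credits

The starting point is the idea of [BGP], which goes back to Dyer–Sinclair–Vigoda–Weitz. If one extra particle has a small effect on the birth rate, then the birth–death dynamics relaxes uniformly in the volume, and this forces uniqueness. Long range requires three changes.

First, the effect of one particle is not integrable, but it is almost negative definite. We therefore use the one-sided $L^2$ condition of [KKO].

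Second, the birth rate in a large hole is enormous. Theorem 4 replaces the supremum of the birth rate by a third moment under pinned measures, and Lemma 6 bounds this moment for *every* pinning. These are the main new steps. Theorem 4 uses the trickle-down equation [Op, AKV, C+] with a new barrier, in the spirit of [ALO], and the conservation of variance of [CE, KVZ]. Lemma 6 is inspired by the incompressibility and isotropic averaging estimates of [LRY, Th].

Third, finite speed of propagation is unavailable. We play concentration against the large deviation lower bound instead. For lattice systems, uniqueness was derived from concentration in [CMRU].

## 2. The large deviation principle and the key estimate

We use the following published facts from [LS].

**(LS1)** On stationary processes, $\mathbb W(\cdot,m)$ and $\mathrm{ent}$ are affine, bounded below and lower semicontinuous, and $\mathrm{ent}$ has compact sublevel sets. The minimum of $\mathcal F^m_\beta$ is finite and attained. Dilation maps the minimizers of $\mathcal F_{\beta m^{s/d}}$ onto those of $\mathcal F^m_\beta$.

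**(LS2)** [LS, Theorem 1]. For admissible $V$, $\mathrm{Emp}_N$ satisfies a large deviation principle at speed $N$ in the weak topology, with good rate function $\overline{\mathcal F}-\min\overline{\mathcal F}$. Here
$$\overline{\mathcal F}(\bar P)=\int_\Sigma\mathcal F_\beta^{\mu_V(x)}(\bar P^x)\,dx$$
for $\bar P=|\Sigma|^{-1}\int_\Sigma\delta_x\otimes\bar P^x\,dx$ with stationary $\bar P^x$.

Since $\mathcal F_\beta$ does not involve $V$, we may choose a convenient *reference potential*. Let $\Sigma$ be the centred closed ball of volume one. In the logarithmic case take $V=\pi|x|^2$. In the Riesz case put $\alpha=d-s\in(0,2]$ and take
$$V=2(\zeta-g*1_\Sigma).$$
Here $\zeta\ge0$ is smooth and radial, vanishes exactly on $\Sigma$, and is a multiple of $|x|^{\alpha/2}$ for large $|x|$. We fix its size in Section 4.

In both cases the Euler–Lagrange conditions give $\mu_V=1_\Sigma$. The hypotheses of [LS] concern the semicontinuity and growth of $V$, the regularity of $\mu_V$ on its support, and the regularity of $\partial\Sigma$. They hold because $V$ is continuous and grows like a power, and $\mu_V$ is constant on a ball.

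Fix $\psi$. Put $h=1-e^{-\psi}$, $b=\int h$ and $\Sigma_N=N^{1/d}\Sigma$. For a finite set $\eta\subset\mathbb R^d$ define
$$F(\eta)=\int_{\Sigma_N}\prod_{x\in\eta}\big(1-h(x-y)\big)\,dy\in[0,N].$$
For the rescaled configuration $X=\{N^{1/d}x_i\}$ we have $F(X)/N=\int e^{-\mathcal C(\psi)}\,d\,\mathrm{Emp}_N$.

**Proposition 3.** *Take the reference potential and $\beta\le\beta_0$. For each $\psi$ there are $c>0$ and numbers $e_N\in[0,1]$ such that, for every $\delta>0$,*
$$\mathbb P_{N,\beta}\big(|F(X)/N-e_N|\ge\delta\big)\le\exp\big(-c\delta^2N+o(N)\big).$$

Sections 3–5 prove this in the Riesz case, and Section 6 in the logarithmic case. Section 7 deduces the theorems.

## 3. A Poincaré inequality for birth–death dynamics

Configurations in this section are finite subsets of $\mathbb R^d$. We write $+$ for union, $\xi(f)=\sum_{x\in\xi}f(x)$, and $\int d\xi=\sum_n\frac1{n!}\int dx_1\cdots dx_n$.

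Let $w>0$ be a measurable weight on configurations. Its *birth rate* is
$$r_x(\eta)=w(\eta+x)/w(\eta)\quad(x\notin\eta),\qquad r_x(\eta)=0\quad(x\in\eta).$$
Assume $r_x(\eta)\le\Lambda(x)$ for some bounded integrable $\Lambda$. This assumption is only qualitative: the conclusions do not depend on $\Lambda$.

The dynamics with births at rate $r_x(\eta)\,dx$ and deaths at rate one is reversible for $\mathbf P\propto w(\xi)\,d\xi$. Its Dirichlet form is
$$\mathcal E(U)=\mathbf E\sum_{x\in X}\big(U(X)-U(X\setminus x)\big)^2 .$$

For $z\in[0,1]$, a *pinned* configuration $\eta$, and bounded $\varphi$, put
$$[\varphi]_{z,\eta}=\int z^{|\xi|}w(\eta+\xi)\varphi(\eta+\xi)\,d\xi,\qquad Z_z(\eta)=[1]_{z,\eta},\qquad\mathbf E_{z,\eta}\varphi=\frac{[\varphi]_{z,\eta}}{Z_z(\eta)}.$$
Under $\mathbf E_{z,\eta}$ the configuration is $X=\eta+\xi$. Its free part $\xi$ has correlation functions
$$\rho_{z,\eta}(x_1,\dots,x_k)=z^k\,Z_z(\eta+x_1+\dots+x_k)/Z_z(\eta).$$
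We set these to zero at coincident or pinned points. Directly from the series,
$$\partial_z[\varphi]_{z,\eta}=\int[\varphi]_{z,\eta+y}\,dy,\qquad Z_z(\eta+x)=[r_x]_{z,\eta}\quad(x\notin\eta),\tag{1}$$
$$\mathbf E_{z,\eta}\big[\varphi(X)\,\xi(f)\big]=\int f(y)\,\rho_{z,\eta}(y)\,\mathbf E_{z,\eta+y}\varphi\;dy.\tag{2}$$

**Theorem 4.** *Suppose that for some $\kappa>0$, and for all $\eta$, $x$, $z\in(0,1]$ and bounded $f$,*
$$\iint f(x)f(y)\,r_x(\eta)\big(r_y(\eta+x)-r_y(\eta)\big)\,dx\,dy\le\kappa\int f(x)^2r_x(\eta)^2\,dx,\tag{A}$$
$$z^2\,\mathbf E_{z,\eta}\,r_x^3\le(4\kappa)^{-2}\,\mathbf E_{z,\eta}\,r_x.\tag{B}$$
*Then:*

1. *$\operatorname{Var}_{z,\eta}\xi(f)\le\frac32\int f^2\rho_{z,\eta}$ for all $z$, $\eta$ and bounded $f$.*
2. *If $U(X)=\sum_{S\subset X,\,|S|=k}\phi(S)$ with $\phi\ge0$ bounded, then $\operatorname{Var}_{\mathbf P}U\le4k^2\,\mathcal E(U)$.*

**Proof of part 1.** We suppress $z$ from the notation. Define
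$$D_\eta(x)=[r_x]_\eta,\qquad Q_\eta(x,y)=Z(\eta+x+y)-\frac{D_\eta(x)D_\eta(y)}{Z(\eta)},$$
$$M_\eta(x)=\kappa[r_x^2]_\eta+4\kappa^2z\,[r_x^3]_\eta .$$
The associated quadratic forms are $D_\eta(f)=\int f^2D_\eta$, $M_\eta(f)=\int f^2M_\eta$ and $Q_\eta(f)=\iint f(x)f(y)Q_\eta(x,y)$. Then
$$\operatorname{Var}_{z,\eta}\xi(f)=\frac z{Z(\eta)}\big(D_\eta(f)+zQ_\eta(f)\big),\qquad\int f^2\rho_{z,\eta}=\frac z{Z(\eta)}D_\eta(f).$$

*Step 1: the barrier.* Put $u=M_\eta/D_\eta$. By Cauchy–Schwarz and (B) respectively, each of the two terms of $M_\eta(x)$ is at most $\kappa([r_x]_\eta[r_x^3]_\eta)^{1/2}$. Using (B) once more,
$$u(x)^2D_\eta(x)\le4\kappa^2[r_x^3]_\eta,\qquad zu\le\tfrac12.\tag{3}$$
It therefore suffices to show that $\Delta_\eta(f):=Q_\eta(f)-M_\eta(f)\le0$. At $z=0$ this is (A).

*Step 2: evolution in $z$.* By (1),
$$\partial_zD_\eta=\int D_{\eta+y}\,dy,\qquad\partial_zM_\eta(x)=\int M_{\eta+y}(x)\,dy+4\kappa^2[r_x^3]_\eta,\tag{4}$$
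$$\partial_zQ_\eta(f)=\int Q_{\eta+y}(f)\,dy+\int\frac{\big(\int Q_\eta(x,y)f(x)\,dx\big)^2}{D_\eta(y)}\,dy.\tag{5}$$
To check (5), let $a(\eta)=\int fD_\eta/Z(\eta)$, so that
$$Q_\eta(f)=\iint f(x)f(x')Z(\eta+x+x')\,dx\,dx'-Z(\eta)a(\eta)^2 .$$
The double integral, $Z$ and $Za$ all obey the first equation in (1). The quotient rule then gives
$$\partial_z(Za^2)(\eta)=\int(Za^2)(\eta+y)\,dy-\int Z(\eta+y)\big(a(\eta+y)-a(\eta)\big)^2\,dy.\tag{6}$$
Finally, $Z(\eta+y)\big(a(\eta+y)-a(\eta)\big)=\int Q_\eta(x,y)f(x)\,dx$.

*Step 3: a maximum principle.* Below, $K$ denotes constants depending only on $\Lambda$ and $\kappa$. Since $Z(\eta+x)\le\Lambda(x)Z(\eta)$, we have
$$|Q_\eta(x,y)|\le D_\eta(x)\Lambda(y),\qquad\int D_{\eta+y}\,dy\le KD_\eta,\qquad u\le K.$$
As $Q_\eta$ is symmetric, it follows that $\Delta_\eta(f)=\langle f,Tf\rangle$ for a self-adjoint operator $T$ on $L^2(D_\eta\,dx)$ with $\|T\|\le K$. The last term of (5) equals $\|(T+u)f\|^2$. Hence (4) and (5) give
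$$|\partial_z\Delta_\eta(f)|\le KD_\eta(f),\qquad0\le\partial_zD_\eta(f)\le KD_\eta(f).$$
So the function
$$\gamma(z)=\max\Big\{0,\ \sup_{\eta,f}\frac{\Delta_\eta(f)}{D_\eta(f)}\Big\}$$
is $K$-Lipschitz, and $\gamma(0)=0$.

Put $S=\gamma D_\eta(f)-\Delta_\eta(f)=\langle f,(\gamma-T)f\rangle\ge0$. Since $0\le\gamma-T\le K$, we have $\|Tf\|\le\gamma\|f\|+K\sqrt S$. By (3)–(5),
$$\partial_z\Delta_\eta(f)\le\int\Delta_{\eta+y}(f)\,dy+\|(T+u)f\|^2-\|uf\|^2\le K\gamma\|f\|^2+K\|f\|\sqrt S .$$

Fix $z$ and normalize $f$ so that $D_\eta(f)=1$ at $z$. On $[z,z+\delta]$ the quantities $\gamma$, $S$ and $D_\eta(f)$ vary by at most $K\delta$. Therefore, with $S$ evaluated at $z$,
$$\Delta_\eta(f)\big|_{z+\delta}\le\gamma(z)-S+K\delta\big(\gamma(z)+\sqrt S+\sqrt\delta\big)\le(1+K\delta)\gamma(z)+K\delta^{3/2}.$$
Since $D_\eta(f)\ge1$ at $z+\delta$, the same bound holds for $\gamma(z+\delta)$. Iterating from $z=0$ and letting $\delta\to0$ gives $\gamma\equiv0$. ∎

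**Proof of part 2.** Let $X\sim\mathbf P$. Obtain $Y_z$ from $X$ by deleting each point independently with probability $z$. Then $Y_z$ has density $(1-z)^{|\eta|}Z_z(\eta)/Z_1(\emptyset)$, and conditional expectation given $Y_z=\eta$ is $\mathbf E_{z,\eta}$.

For bounded $\varphi$ put $a(\eta)=\mathbf E_{z,\eta}\varphi$ and
$$v(z)=\mathbf E\operatorname{Var}(\varphi(X)\mid Y_z)=\mathbf E\varphi^2-\frac1{Z_1(\emptyset)}\int(1-z)^{|\eta|}(Za^2)(\eta)\,d\eta .$$
Identity (6) holds for this $a$ as well. Its first term cancels the derivative of $(1-z)^{|\eta|}$. With $G_\eta(y)=a(\eta+y)-a(\eta)$, we obtain
$$v'(z)=\frac1z\,\mathbf E\int G_{Y_z}^2\,\rho_{z,Y_z}.$$

By (2), $\int G_\eta^2\rho_{z,\eta}=\operatorname{Cov}_{z,\eta}(\varphi,\xi(G_\eta))$. Cauchy–Schwarz and part 1 give $\int G_\eta^2\rho_{z,\eta}\le\frac32\operatorname{Var}_{z,\eta}\varphi$. Thus $v'\le\frac3{2z}v$, and
$$\operatorname{Var}_{\mathbf P}\varphi=v(1)\le z^{-3/2}\,\mathbf E\operatorname{Var}(\varphi(X)\mid Y_z).\tag{7}$$
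By density, (7) extends to $L^2(\mathbf P)$. It applies to $U$, because $|X|$ has all exponential moments.

Now $\mathbf E[U(Y_z)\mid X]=(1-z)^kU(X)$. The Efron–Stein inequality and $\phi\ge0$ give $\mathbf E\operatorname{Var}(U(Y_z)\mid X)\le z\,\mathcal E(U)$. Hence
$$\mathbf E\operatorname{Var}(U(X)\mid Y_z)\le\operatorname{Var}\big(U(X)-U(Y_z)\big)\le k^2z^2\operatorname{Var}U+z\,\mathcal E(U).$$
Insert this in (7) and take $\sqrt z=1/(2k^2)$. ∎

## 4. The Riesz gas satisfies the criterion

In this section $\beta\le1$. The constants $C,C_1,c_1,c_g,\kappa_0,\rho_*$ depend only on $d$ and $s$.

Let $p_\theta$ be the probability density with Fourier transform $e^{-\theta|k|^\alpha}$; it exists because $\alpha\le2$. We use the standard facts
$$g=c_g\int_0^\infty p_\theta\,d\theta,\qquad\hat g=c_g|k|^{-\alpha},\qquad p_\theta\le C\theta^{-d/\alpha},$$
and $p_\theta(y)\le C\theta|y|^{-d-\alpha}$ when $\alpha<2$. In particular,
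$$g-p_\theta*g=c_g\int_0^\theta p_{\theta'}\,d\theta',\qquad p_\theta*g\le C\theta^{-s/\alpha}.\tag{8}$$

The second differences of $\zeta$ satisfy
$$|\zeta(x+y)+\zeta(x-y)-2\zeta(x)|\le C\min(|y|^2,|y|^{\alpha/2}).$$
Integrating against $p_\theta$ gives $p_\theta*\zeta-\zeta\le C\theta$. We multiply $\zeta$ by a constant so that this holds with $C=c_g$.

In microscopic coordinates the external potential is
$$V_N=\zeta_N-\Phi,\qquad\zeta_N(x)=N^{\alpha/d}\zeta(N^{-1/d}x),\qquad\Phi=g*1_{\Sigma_N}.$$
By scaling and (8),
$$p_\theta*V_N-V_N\le2c_g\theta.\tag{9}$$

Put $\varepsilon=\beta^{d/s}$ and $t_0=\varepsilon/(1+b)^2$. For any $\lambda>0$ and $|t|\le t_0$, consider the weight
$$w(\eta)=\lambda^{|\eta|}\exp\Big(-\beta\sum_{\{x,y\}\subset\eta}g(x-y)-\beta\,\eta(V_N)+tF(\eta)\Big).$$
Call its law $\mathbf P^{\lambda,t}$. Conditioned on $|X|=N$, the law $\mathbf P^{\lambda,0}$ is the rescaled $\mathbb P_{N,\beta}$.

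The birth rate is
$$r_x(\eta)=\lambda\exp\Big(-\beta\sum_{y\in\eta}g(x-y)-\beta V_N(x)-tB_x(\eta)\Big),$$
where
$$B_x(\eta)=\int_{\Sigma_N}h(x-v)\prod_{y\in\eta}(1-h(y-v))\,dv\in[0,b].$$
It is bounded by $\Lambda=\lambda e^{1-\beta V_N}$, which is bounded and integrable.

**Lemma 5.** *Condition (A) holds with $\kappa=(\kappa_0+e)\varepsilon$.*

**Proof.** We first show that the Fourier transform of $1-e^{-g}$ is bounded below. Write $1-e^{-g}=g-\chi$, and fix $s'$ with $s<s'<\min(2s,d)$. Then $0\le\chi\le g$. For $|x|\ge\frac12$, the derivatives of $\chi$ of order $j\ge0$ are $O(|x|^{-s'-j})$.

Use a smooth dyadic partition of unity to write $\chi=\sum_{j\ge0}\chi_j$. The piece $\chi_0$ is integrable. For $j\ge1$, integration by parts gives
$$|\hat\chi_j(k)|\le C\,2^{j(d-s')}(1+2^j|k|)^{-d}.$$
These bounds sum to at most $C|k|^{s'-d}$, which is locally integrable. So the Fourier transform of $1-e^{-g}$ is a function, and it is at least
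$$c_g|k|^{s-d}-C|k|^{s'-d}-C\ge-\kappa_0 .$$

Since $\beta g(x)=g(\beta^{-1/s}x)$, Plancherel's theorem gives
$$\iint f(x)f(y)\big(e^{-\beta g(x-y)}-1\big)\,dx\,dy\le\kappa_0\varepsilon\int f^2.$$
This holds first for Schwartz functions, and then for $f\in L^1\cap L^2$ by approximation.

Next, $0\le B_y(\eta)-B_y(\eta+x)\le\tilde h(x-y)$, where $\tilde h(x)=\int h(x+v)h(v)\,dv$. We have $\tilde h\le b$ and $\int\tilde h=b^2$. Therefore
$$\Big|\frac{r_y(\eta+x)}{r_y(\eta)}-e^{-\beta g(x-y)}\Big|\le e|t|\,\tilde h(x-y).$$
The kernel on the right has $L^2$ operator norm at most $e|t|b^2\le e\varepsilon$. Apply both bounds to the function $x\mapsto f(x)r_x(\eta)$. ∎

**Lemma 6.** *For all $N$, $\lambda$, $|t|\le t_0$, $z\in(0,1]$ and $\eta$,*
$$\rho_{z,\eta}(x_1,\dots,x_k)\le\rho_*^k,\qquad z^2\,\mathbf E_{z,\eta}\,r_x^3\le(C_1\rho_*)^2\,\mathbf E_{z,\eta}\,r_x .$$

**Proof.** Put $\tau=\beta^{\alpha/s}$, so that $\beta\tau=\varepsilon$. Let $\sigma=\tau^{-1}\int_\tau^{2\tau}p_\theta\,d\theta$. This is a probability density, and $\beta\,\sigma*g\le C$ by (8).

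Fix a configuration $X$ and a point $x\notin X$, and let $\ell(y)=\log r_y(X)$. For $\theta\le2\tau$, (8) and (9) give
$$p_\theta*\ell(x)\ge\ell(x)+\beta c_g\sum_{y\in X}\int_0^\theta p_{\theta'}(x-y)\,d\theta'-c_1\varepsilon,\qquad c_1=4c_g+1.$$
In particular,
$$\sigma*\ell(x)\ge\ell(x)-c_1\varepsilon,\tag{10}$$
$$p_{2\tau}*\ell(x)\ge\ell(x)+c_g\varepsilon\sum_{y\in X}\sigma(x-y)-c_1\varepsilon.\tag{11}$$

*Powers of the birth rate.* Let $X'$ consist of at most two points outside $X$; it may contain $x$. Then
$$\log r_y(X+X')\ge\ell(y)-\beta\sum_{v\in X'}g(y-v)-\varepsilon .$$
Jensen's inequality, (10) and the bound on $\beta\,\sigma*g$ yield
$$r_x(X)\le C_1\int\sigma(x-y)\,r_y(X+X')\,dy .$$
Apply this with $X'=\{x\}$, and then with $X'=\{x,y\}$. The products $r_x(X)\,r_y(X+x)$ and $r_x(X)\,r_y(X+x)\,r_{y'}(X+x+y)$ telescope to ratios of weights. Writing $\rho=\rho_{z,\eta}$, we get
$$z^2\,\mathbf E_{z,\eta}\,r_x^2\le C_1\int\sigma(x-y)\,\rho(x,y)\,dy,\tag{12}$$
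$$z^3\,\mathbf E_{z,\eta}\,r_x^3\le C_1^2\iint\sigma(x-y)\,\sigma(x-y')\,\rho(x,y,y')\,dy\,dy'.\tag{13}$$

*The density.* By (11), Jensen's inequality and $e^v\ge1+v$,
$$\int p_{2\tau}(x-y)\,r_y(X)\,dy\ge r_x(X)\Big(1-c_1\varepsilon+c_g\varepsilon\sum_{y\in X}\sigma(x-y)\Big).$$
Discard the pinned points from the sum and apply $z\mathbf E_{z,\eta}$. By (1) and (2),
$$p_{2\tau}*\rho(x)\ge(1-c_1\varepsilon)\rho(x)+c_g\varepsilon\int\sigma(x-y)\rho(x,y)\,dy .$$
Since $\rho(x)^2=(z\mathbf E_{z,\eta}r_x)^2\le z^2\mathbf E_{z,\eta}r_x^2$, (12) turns this into
$$p_{2\tau}*\rho(x)\ge(1-c_1\varepsilon)\rho(x)+\frac{c_g\varepsilon}{C_1}\rho(x)^2 .$$
The left side is at most $\sup\rho$, which is finite. Letting $\rho(x)$ approach $\sup\rho$ gives
$$\sup\rho\le\rho_*:=c_1C_1/c_g .$$

This holds for every pinning, and
$$\rho_{z,\eta}(x_1,\dots,x_k)=\prod_{j=1}^k\rho_{z,\eta+x_1+\dots+x_{j-1}}(x_j)\le\rho_{z,\eta}(x_1)\,\rho_*^{k-1}.$$
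Both claims follow, the second by (13). ∎

We now fix $\beta_0\le1$ so that
$$4(\kappa_0+e)\,C_1\rho_*\,\beta_0^{d/s}\le1 .$$
This choice depends only on $d$ and $s$. For $\beta\le\beta_0$, Theorem 4 applies to every $\mathbf P^{\lambda,t}$ with $|t|\le t_0$.

**Lemma 7.** *For $\beta\le\beta_0$ there is $c>0$, independent of $N$ and $\lambda$, such that for all $\delta>0$,*
$$\mathbf P^{\lambda,0}\big(|F-\mathbf E^{\lambda,0}F|\ge\delta N\big)\le2e^{-c\delta^2N}.$$

**Proof.** Expanding the product gives $F=N+\sum_{k\ge1}(-1)^kU_k$, where
$$U_k(X)=\sum_{S\subset X,\,|S|=k}\phi(S),\qquad\phi(S)=\int_{\Sigma_N}\prod_{x\in S}h(x-y)\,dy\in[0,b].$$
The series is dominated by $b\,2^{|X|}$, so it converges in $L^2(\mathbf P^{\lambda,t})$.

Let $R$ be the diameter of the support of $h$, and let $n_x$ count the points of $X\setminus x$ within distance $R$ of $x$. Then
$$0\le U_k(X)-U_k(X\setminus x)\le\phi(\{x\})\binom{n_x}{k-1}\le\phi(\{x\})\,2^{1-k}\,3^{n_x}.$$
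Use $9^n=\sum_j8^j\binom nj$, the correlation bound of Lemma 6, and $\int\phi(\{x\})^2dx\le b^2N$. With $\omega_d$ the volume of the unit ball, this gives
$$\mathcal E(U_k)\le4^{1-k}\rho_*\exp(8\rho_*\omega_dR^d)\,b^2N .$$

By Theorem 4, the standard deviation of $U_k$ is $O(k2^{-k}\sqrt N)$. Summing over $k$, we find $\operatorname{Var}_{\mathbf P^{\lambda,t}}F\le C_hN$ for $|t|\le t_0$, where $C_h$ depends only on $d$, $s$ and $h$.

This variance is the second derivative in $t$ of $\log\mathbf E^{\lambda,0}e^{tF}$. Hence
$$\log\mathbf E^{\lambda,0}e^{t(F-\mathbf E^{\lambda,0}F)}\le C_hNt^2/2\qquad(|t|\le t_0).$$
For $\delta\le1$, apply Markov's inequality with $t=\pm\delta\min(t_0,1/C_h)$. For $\delta>1$ the event is empty. ∎

## 5. Fixing the number of particles

**Lemma 8.** *In the Riesz case with $\beta\le\beta_0$, one can choose $\lambda=\lambda_N$ so that*
$$\mathbf P^{\lambda,0}(|X|=N)\ge\exp\big(-CN^{1-s/(2d)}\big).$$

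**Proof.** Constants may now depend on $\beta$. Take $N$ large, and consider only particle numbers $n$ with $|n-N|\le3\sqrt N$. Let $\nu=1_{\Sigma_N}dx$ and $I=\int\Phi\,d\nu=CN^{2-s/d}$. For $X=\{x_1,\dots,x_n\}$ put
$$H_0=\sum_{i<j}g(x_i-x_j)-X(\Phi)+\frac I2,\qquad H=H_0+X(\zeta_N),\qquad L=X(\Phi)-I.$$
Let $\mathcal Z_n(\beta)=\frac1{n!}\int e^{-\beta H}$, and let $\langle\cdot\rangle_n$ be the corresponding expectation.

*Energy bounds.* Split $g=g_0+g_1$ with $g_1=p_1*g$. Then $g_1$ is bounded and positive definite, while $g_0\ge0$ has integral $c_g$. Put
$$q=\iint g_1(x-y)\,d(X-\nu)(x)\,d(X-\nu)(y)\ge0.$$
The $g_1$ part of $H_0$ equals $(q-ng_1(0))/2$, and its $g_0$ part is at least $-c_gn$. The $g_0$ part of $L=\iint g\,d\nu\,d(X-\nu)$ is $O(N)$. Its $g_1$ part is at most $\sqrt{Iq}$ in absolute value, by Cauchy–Schwarz. Thus
$$H_0\ge q/2-CN,\qquad|L|\le CN+\sqrt{Iq}.\tag{14}$$

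Since $\int e^{-\beta\zeta_N/2}\le CN$, (14) gives $\mathcal Z_n(\beta/2)\le e^{CN}$. For $n$ independent uniform points in $\Sigma_N$, the mean of $H$ is at most $I(n-N)^2/(2N^2)\le CN$. So Jensen's inequality gives $\mathcal Z_n(\beta)\ge e^{-CN}$.

Therefore $e^{\beta\langle H\rangle_n/2}\le\mathcal Z_n(\beta/2)/\mathcal Z_n(\beta)\le e^{CN}$. By (14), $\langle q\rangle_n\le CN$, and so
$$\langle|L|\rangle_n\le CNa_N,\qquad a_N=N^{\alpha/(2d)}.$$

*Adding a particle.* Write $\mathcal Z_n=\mathcal Z_n(\beta)$. Restrict the new particle to $\Sigma_N$ and apply Jensen's inequality:
$$\frac{(n+1)\mathcal Z_{n+1}}{\mathcal Z_n}\ge N\exp\big(-\beta\langle L\rangle_n/N\big)\ge Ne^{-Ca_N}.$$

*Removing a particle.* Let $J=\int e^{-\beta\zeta_N}\le CN$ and $W_i=\sum_{j\ne i}g(x_i-x_j)-\Phi(x_i)$. Since $\sum_iW_i=2H_0+L$,
$$\frac{J\mathcal Z_{n-1}}{n\mathcal Z_n}=\langle e^{\beta W_1}\rangle_n\ge\exp\big(\beta\langle2H_0+L\rangle_n/n\big)\ge e^{-Ca_N}.$$
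Together these show that $|\log(\mathcal Z_{n+1}/\mathcal Z_n)|\le Ca_N$ throughout the range considered.

*Choice of $\lambda$.* The mean of $|X|$ increases continuously from $0$ to $\infty$ with $\lambda$. Choose $\lambda$ so that it equals $N$, and let $\pi_n=\mathbf P^{\lambda,0}(|X|=n)$.

By Theorem 4, $\operatorname{Var}|X|\le3N/2$. Chebyshev's inequality then gives an $n_0$ with $|n_0-N|\le2\sqrt N$ and $\pi_{n_0}\ge1/(8\sqrt N)$. We have $\pi_{n+1}/\pi_n=\lambda\mathcal Z_{n+1}/\mathcal Z_n$ and $\pi_{n_0\pm1}/\pi_{n_0}\le8\sqrt N$. It follows that $|\log\lambda|\le Ca_N$.

Moving from $n_0$ to $N$ one step at a time gives $\log\pi_N\ge-Ca_N\sqrt N=-CN^{1-s/(2d)}$. ∎

Since $s>0$, Lemmas 7 and 8 prove Proposition 3 in the Riesz case, with $e_N=\mathbf E^{\lambda_N,0}F/N$.

## 6. The planar logarithmic gas

Here we use the dynamics in which a particle dies and is immediately reborn, the bases-exchange walk. Let $\pi$ be a probability measure on the $N$-element subsets of a finite set, positive on all of them. Its generating polynomial is $\mathsf p(y)=\sum_S\pi(S)\prod_{x\in S}y_x$. We use two published results.

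* If the Hessian of every derivative of $\mathsf p$ of order $N-2$ has at most one positive eigenvalue, then $\mathsf p$ is Lorentzian, or equivalently strongly log-concave [BH, Theorems 2.25 and 2.30].
* If $\mathsf p$ is strongly log-concave and $F$ changes by at most $b$ when one element is exchanged, then $\pi(|F-\pi F|\ge v)\le2\exp(-cv^2/(Nb^2))$, with an absolute constant $c>0$ [CGM].

Let $0<\beta\le2$. On a finite grid in $\mathbb R^2$, take
$$\pi(S)\propto\prod_{\{x,y\}\subset S}|x-y|^\beta\prod_{x\in S}e^{-\beta NV(x)/2}.$$
Each relevant Hessian has the form $(a_xa_y|x-y|^\beta)_{x,y}$ with $a_x\ge0$. By Schoenberg's theorem, the kernel $|x-y|^\beta$ is negative semidefinite on vectors with zero sum. So each Hessian has at most one positive eigenvalue. (Log-concavity of fractional powers of determinantal weights appears in [ALOV].)

The function $F(N^{1/2}S)$ changes by at most $b$ when one point is moved, and it is a bounded continuous function of the $N$ points. Refine the grid and then enlarge it, so that $\pi$ converges weakly to $\mathbb P_{N,\beta}$. The concentration bound passes to the limit. This proves Proposition 3, with $e_N=\mathbb E_{N,\beta}F/N$. ∎

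## 7. Proofs of the main theorems

**Theorem 1, part 1.** Use the reference potential, for which $\min\overline{\mathcal F}=\min\mathcal F_\beta$. Fix $\psi$ and pass to a subsequence along which $e_N\to e_\infty$.

Let $P$ be stationary with finite free energy, and let $0<\delta<|\mathcal L_P(\psi)-e_\infty|$. The set
$$\Big\{\bar P:\ \Big|\int e^{-\mathcal C(\psi)}\,d\bar P-e_\infty\Big|>\delta\Big\}$$
is open and contains $1_\Sigma\,dx\otimes P$. By (LS2), the probability that $\mathrm{Emp}_N$ lies in it is at least
$$\exp\big(-N(\mathcal F_\beta(P)-\min\mathcal F_\beta)-o(N)\big).$$
By Proposition 3, along the subsequence this probability is at most $\exp(-c\delta^2N+o(N))$. Hence
$$\mathcal F_\beta(P)-\min\mathcal F_\beta\ge c\,|\mathcal L_P(\psi)-e_\infty|^2 .$$
In particular, every minimizer has $\mathcal L_P(\psi)=e_\infty$. Laplace functionals determine point processes, so the minimizer is unique. The last display is then the stated inequality.

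**Theorem 1, part 2.** The function $\beta\mapsto\min\mathcal F_\beta$ is finite and concave, hence continuous. Let $\beta_n\to\beta$ in $(0,\beta_0]$. By (LS1), the sequence $P_{\beta_n}$ is relatively compact and each limit point minimizes $\mathcal F_\beta$. So $P_{\beta_n}\to P_\beta$.

Both terms of the free energy are lower semicontinuous and their sum converges, so each term converges. Thus $\frac12\mathbb W(P_\beta,1)$ is a continuous supergradient of the concave function $\min\mathcal F_\beta$, which is therefore $C^1$.

**Theorem 2, parts 1 and 2.** By scaling, $P_{\beta,m}$ is the unique minimizer of $\mathcal F_\beta^m$, and it depends continuously on $m>0$. So the good rate function in (LS2) vanishes only at the stated limit. The large deviation upper bound gives part 1.

By [AS, Theorem 3], the local empirical field in part 2 satisfies a large deviation principle at speed $R^d$. Its rate function is $\mathcal F_\beta^m-\min\mathcal F_\beta^m$ with $m=\mu_V(x_0)$. The same argument applies.

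**Theorem 1, part 3.** The reference potential is radial, so the law of its untagged empirical field is invariant under $O(d)$. This field converges in probability to $P_\beta$, so $P_\beta$ is invariant under $O(d)$. It is also ergodic. Otherwise it would be a mixture of two distinct stationary processes, and both would minimize the affine functional $\mathcal F_\beta$.

Mixing follows from a standard argument for the Euclidean group. Let $f\in L^2(P_\beta)$ have mean zero. By ergodicity, its spectral measure under translations has no atom at the origin. The rotation average $\bar\sigma$ of this measure is therefore a mixture of uniform measures on spheres of positive radius. Since $d\ge2$, the Fourier transform of $\bar\sigma$ vanishes at infinity. The same is true of every finite measure absolutely continuous with respect to $\bar\sigma$, as one sees by approximating its density with trigonometric polynomials.

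For a bounded probability density $\chi$ on $O(d)$, put $f_\chi=\int\chi(O)\,f\circ O\,dO$. By Jensen's inequality, the spectral measure of $f_\chi$ is at most $\|\chi\|_\infty\bar\sigma$. So the autocorrelation of $f_\chi$ vanishes at infinity. As $\chi$ concentrates at the identity, $f_\chi\to f$ in $L^2$, so the same holds for $f$. Polarization gives mixing.

**Theorem 2, part 3.** Let $A$ generate the rotations in the first two coordinates, so that $Ax\ne0$ for almost every $x$. Put $m(x)=\mathcal L_{P_{\beta,\mu_V(x)}}(\psi)$ and
$$\varphi_T(x,\mathcal C)=\frac1T\int_0^T\exp\big(-\mathcal C(\psi(\cdot+vAx))\big)\,dv .$$

The rotation $\exp(vN^{-1/d}A)$ preserves $\mathbb P_{N,\beta}$. It moves a point $y$ of $\mathcal C_x$ to $y+vAx+o(1)$, uniformly for $x\in\Sigma$, $v\in[0,T]$ and bounded $y$. Also, $\psi$ is uniformly continuous, and $\int_\Sigma\mathcal C_x(B)\,dx\le|B|$ for every ball $B$. Hence
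$$\int_\Sigma\big|\mathbb E\,e^{-\mathcal C_x(\psi)}-\mathbb E\,\varphi_T(x,\mathcal C_x)\big|\,dx\to0 .$$

Apply part 1 of Theorem 2 to the bounded, almost everywhere continuous function $|\varphi_T(x,\mathcal C)-m(x)|$. This gives
$$\limsup_{N\to\infty}\int_\Sigma\big|\mathbb E\,e^{-\mathcal C_x(\psi)}-m(x)\big|\,dx\le\int_\Sigma\int|\varphi_T(x,\mathcal C)-m(x)|\,dP_{\beta,\mu_V(x)}(\mathcal C)\,dx .$$
By mixing and dominated convergence, the right side tends to zero as $T\to\infty$. ∎
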